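# Uniqueness of rough solutions of KdV and mKdV without decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ouyang proved that Green solutions of KdV are unique in $C_tH^{-1}(\mathbb R)$, and that Green solutions of defocusing mKdV are unique in $C_tL^2(\mathbb R)$. We prove uniqueness in $L^\infty_tH^{-1}_{\rm loc}$ and $C_tL^2_{\rm loc}$ respectively, with no decay or growth assumption. This covers KdV in $H^{-1}(\mathbb T)$ and KdV with white noise data on the line, the remaining cases of a question of Killip, Murphy and Vişan. We also prove that distributional solutions of KdV are unique in $L^\infty_tL^2_{\rm uloc}$, and that focusing and defocusing mKdV are unconditionally well-posed in $H^s(\mathbb R)$ and $H^s(\mathbb T)$ for $s\ge 1/6$.

## 1. Introduction

We consider real solutions of
$$q_t=-q'''+3(q^2)' \quad\text{(KdV)},\qquad\qquad u_t=-u'''\pm2(u^3)'\quad\text{(mKdV)}$$
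on $I\times\mathbb R$, where $I$ is a compact interval containing $0$. Primes denote $x$-derivatives, and the upper sign is defocusing. The subscript "uloc" means that the norms on unit intervals are uniformly bounded.

### Green solutions

Call a real $q\in H^{-1}_{\rm loc}(\mathbb R)$ *limit point* if $-\partial_x^2+q$ is in the limit point case at both ends. This says exactly that there is a unique self-adjoint realization $L_q$, so that $q$ determines the kernel $G(x,y;z)$ of $(L_q-z)^{-1}$. Put
$$h(q;z)(x)=\frac1{2G(x,x;z)}\in H^1_{\rm loc}.$$

**Definition.** A real $q\in L^\infty(I;H^{-1}_{\rm loc})$ is a *Green solution of KdV with datum $q_0$* if $q_0$ and almost every $q(t)$ are limit point, and
$$h(q(t);z)-h(q_0;z)=\partial_x\int_0^t\big(2q(s)+4z\big)\,h(q(s);z)\,ds\qquad\text{for a.e. }t\in I \tag{G}$$
for each $z$ in some subset of $\Omega$ that has an accumulation point in $\Omega$. Here $\Omega=\mathbb C\setminus\mathbb R$. If $L_{q_0}\ge E$ and $L_{q(t)}\ge E$ for a.e. $t$, one may take $\Omega=\mathbb C\setminus[E,\infty)$.

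This notion is due to Killip–Murphy–Vişan [KMV] and rests on a conservation law from [KV]. The class used in [O], where $q\in C(I;H^{-1}(\mathbb R))$ and (G) holds for all large negative $z$, is a special case. The analogous notion for defocusing mKdV is due to Forlano–Killip–Vişan [FKV] and is recalled in Section 6.

### Previous results

The paper [KMV] asked whether Green solutions are unique in $H^{-1}(\mathbb R)$, in $H^{-1}(\mathbb T)$, and for white noise on the line. The questions are restated in the introduction of [CKV].

Ouyang [O] settled the case $C_tH^{-1}(\mathbb R)$ and deduced uniqueness for defocusing mKdV in $C_tL^2(\mathbb R)$. That proof derives local smoothing and then applies a theorem of Klaus–Koch–Liu [KKL]. Local smoothing is false for periodic data and for white noise, and [O] leaves the non-decaying classes open.

For distributional solutions, the best results we know are the following.

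* For KdV, uniqueness holds in $C_tL^2(\mathbb R)$ (Zhou [Zh]), in $C_tL^2(\mathbb T)$ (Babin–Ilyin–Titi [BIT]), and in $L^\infty_{t,x}$ (Chapouto–Killip–Vişan [CKV]).
* For mKdV, it holds in $C_tH^s(\mathbb R)$ for $s>1/4$ (Kwon–Oh–Yoon [KOY]), and in $C_tH^s(\mathbb T)$ for $s\ge1/3$ (Molinet–Pilod–Vento [MPV]).

Gismondi–Ma–Pathak–Radu [GMPR] constructed non-unique generalized solutions of mKdV in $C_tH^s(\mathbb T)$ for all $s<1/6$. They conjectured unconditional well-posedness for $s\ge1/6$; this is the cubic case of their conjecture for generalized KdV.

### New results

**Theorem A.** Two Green solutions of KdV with the same datum agree for a.e. $t\in I$. It suffices that both satisfy (G) for $x$ in one nonempty open interval $J$.

**Theorem B.** Two Green solutions of defocusing mKdV in $C(I;L^2_{\rm loc}(\mathbb R))$ with the same datum coincide.

**Corollary C.**

1. For $q_0\in H^{-1}(\mathbb R)$, the solution of [KV] is the only Green solution with datum $q_0$. For $q_0\in H^{-1}(\mathbb T)$, the same holds for the Kappeler–Topalov solution [KT]. Competitors need not be decaying, periodic, or continuous in time.
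2. Almost surely, the white noise solution of [KMV] is the only Green solution with its datum.
3. Almost surely, the Gibbs solution of mKdV constructed in [FKV] is the only Green solution with its datum.

**Theorem D.** Among distributional solutions that are continuous from $I$ into $\mathcal D'(\mathbb R)$, the datum determines the solution in each of the following classes.

1. For KdV: $q\in L^\infty_tL^2_{\rm uloc}$.
2. For mKdV with either sign: $u\in L^\infty_tL^2_{\rm uloc}\cap L^3_tL^3_{\rm uloc}$.

Part 1 contains the three KdV results listed above. Since $H^{1/6}\subset L^3$, part 2 gives uniqueness in $C_tH^s$ for $s\ge1/6$, on both the line and the circle. Forlano [Fo] proved well-posedness for $0\le s<1/2$ for both signs and both domains. His solutions are $C_tH^s$-limits of smooth ones, so they are distributional solutions when $s\ge1/6$. Thus Theorem D proves the conjecture of [GMPR] for mKdV. All our results concern uniqueness; we make no new existence claim.

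### Method

The identity (G) says that $h\,dx+(2q+4z)h\,dt$ is closed. Its primitive normalizes the Weyl solutions in time (Section 3). We show that the matrix carrying these solutions from time $0$ to time $t$ is entire in $z$, although the Lax equation is not defined at this regularity (Section 4).

Entire matrices that update Weyl functions are familiar for smooth flows; see [Re]. Comparing two of them by the Phragmén–Lindelöf principle follows Bennewitz's proof of the local Borg–Marchenko theorem [Be]. Such a comparison is used in [ST] to prove uniqueness for regular bounded solutions of the defocusing NLS hierarchy.

At our regularity the quotient of the two matrices is only $e^{o(|z|^{1/2})}$ on nonreal rays, so Liouville's theorem does not apply. We show instead that the quotient induces a local operator on $L^2(\mathbb R)$, and that this forces uniqueness (Section 5).

## 2. Weyl solutions

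Write $q=Q'$ with $Q\in L^2_{\rm loc}$. For $f\in H^1_{\rm loc}$, the product $qf$ means $(Qf)'-Qf'$. A function $\psi\in H^1_{\rm loc}$ solves $-\psi''+q\psi=z\psi$ exactly when $\psi$ and $\psi^{[1]}=\psi'-Q\psi$ are locally absolutely continuous and
$$\psi'=Q\psi+\psi^{[1]},\qquad (\psi^{[1]})'=-(Q^2+z)\psi-Q\psi^{[1]}. \tag{2.1}$$
We call $(\psi(0),\psi^{[1]}(0))^T$ the *Cauchy data* of $\psi$. Let $\Phi(x,z)$ be the row vector for which $\Phi\xi$ is the solution with Cauchy data $\xi$. It is entire in $z$ and is $O(e^{C|z|})$ locally uniformly in $x$.

For real limit point $q$ we use the following standard facts; see [EGNT].

**(W1)** For $z\notin\mathbb R$ there are nonzero solutions $\psi_\pm$ that are square integrable near $\pm\infty$. They are unique up to scalars and have no zeros. Put $p_\pm=\psi^{[1]}_\pm/\psi_\pm$. For each $x$, the functions $\pm p_\pm(x;\cdot)$ are Herglotz: they are holomorphic off $\mathbb R$, commute with conjugation, and preserve the upper half-plane. If $\psi_+(0)=1$, then $\int_0^\infty|\psi_+|^2=\operatorname{Im}p_+(0)/\operatorname{Im}z$, and similarly on the left. If $L_q\ge E$, then $\psi_\pm$ also exist, without zeros, for $z<E$, and $p_\pm$ are holomorphic off $[E,\infty)$.

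**(W2)** Normalize $\psi_+\psi_-'-\psi_+'\psi_-=1$, and let $n_\pm$ be the Cauchy data of $\psi_\pm$. Then $G(x,y)=G(y,x)=\psi_+(x)\psi_-(y)$ for $x\ge y$. The Weyl matrix
$$M(z)=\tfrac12\big(n_+n_-^T+n_-n_+^T\big)$$
is a matrix Herglotz function. Let $\rho$ be the real symmetric matrix measure in its Herglotz representation. The map $f\mapsto\hat f=\int f(x)\Phi(x,\cdot)^Tdx$ extends to a unitary $\mathcal F:L^2(\mathbb R)\to L^2(\rho)$ that carries $L_q$ to multiplication by the variable.

If the quadratic form of $-\partial^2+q$ is bounded below by $E$ on $C_c^\infty$, then $q$ is limit point. Indeed, a solution $\psi\in L^2(\mathbb R)$ at $z=E-1$ satisfies $\|\chi\psi\|_2\le\|\chi'\psi\|_2$ for every cutoff $\chi$. Hence $\psi=0$, and the deficiency indices vanish. This applies to every $q\in H^{-1}_{\rm uloc}$. It also applies, with $E=0$, to $q=u^2\pm u'$ for real $u\in L^2_{\rm loc}$.

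Put $w_\pm=\psi_\pm'/\psi_\pm=Q+p_\pm$ and $\mu=h'/h$. Then
$$w_\pm'+w_\pm^2=q-z,\qquad p_\pm'=-z-(Q+p_\pm)^2,\qquad 2h=w_--w_+,\qquad \mu=-w_+-w_-. \tag{2.2}$$
Thus $q-z=-\frac12\mu'+\frac14\mu^2+h^2$, so $h$ determines $q$.

Throughout, we write
$$v=2q+4z,\qquad z=-k^2,\quad\operatorname{Re}k>0.$$
Multiplying the formula for $q-z$ by $2h$ gives, as in [KKL, O],
$$vh=-4k^3-(h-k)''+\tfrac32h\mu^2+2(h-k)^2(h+2k). \tag{2.3}$$

Let $\Sigma$ be the union of the four rays $\arg z=\pm\pi/4,\pm3\pi/4$. On $\Sigma$ we have $\operatorname{Re}k\ge|k|/3$ and $|\operatorname{Im}k|\ge|k|/3$. The next lemma is a local estimate in the spirit of Atkinson [At].

**Lemma 1.** Let $q$ be limit point, with $\|Q\|_{L^2(-R-1,R+1)}\le\Lambda$. There is $C=C(R,\Lambda)$ such that, for $z\in\Sigma$ with $|k|\ge C$,
$$\|p_\pm\pm k\|_{L^\infty(-R,R)}\le C|k|^{1/2},\qquad \|w_\pm\pm k\|_{L^2(-R,R)}\le C .$$
For fixed $q$, the second norm tends to $0$ as $z\to\infty$ in $\Sigma$.

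*Proof.* Assume $\Lambda\ge1$. Let $\tilde Q=Q1_{(-R-1,R+1)}$ and $e_k(x)=e^{-2kx}1_{x>0}$. The function $\tilde Q-2ke_k*\tilde Q$ has $L^2$ norm at most $4\Lambda$. This norm tends to zero as $k\to\infty$, because the Fourier multiplier is $i\xi/(2k+i\xi)$. Also $\|e_k*f\|_2\le C|k|^{-1/2}\|f\|_1$. Hence, for large $|k|$, contraction gives a solution of
$$r=\tilde Q-2ke_k*\tilde Q-e_k*r^2$$
with $\|r\|_2\le5\Lambda$, and $\|r\|_2\to0$.

Put $\tilde p_-=k+r-\tilde Q$. Then $\|\tilde p_--k\|_\infty\le C|k|^{1/2}$ and
$$\tilde p_-'=-2kr-r^2=-z-(\tilde Q+\tilde p_-)^2.$$
Reflection gives a second solution $\tilde p_+=-k+O(|k|^{1/2})$ with the corresponding $L^2$ estimates. So the lemma holds with $\tilde p_\pm$ in place of $p_\pm$.

By conjugation we may take $\operatorname{Im}z>0$. Then $\operatorname{Im}p_+>0$ and $\operatorname{Im}\tilde p_-\le-|k|/4$, so
$$|p_+-\tilde p_-|\ge|k|/4 . \tag{2.4}$$
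Therefore $\zeta=(p_+-\tilde p_+)/(p_+-\tilde p_-)$ satisfies $|\zeta|\le13$. On $(-R-1,R+1)$ the three functions solve the same Riccati equation, which gives $\zeta'=(\tilde p_--\tilde p_+)\zeta$. Since $\operatorname{Re}(\tilde p_--\tilde p_+)\ge|k|/2$, we get $|\zeta|\le13e^{-|k|/2}$ on $[-R,R]$. On that interval
$$p_+-\tilde p_+=\frac{\zeta(\tilde p_+-\tilde p_-)}{1-\zeta}=O\big(|k|e^{-|k|/2}\big).$$
The estimate for $p_-$ follows by reflection. ∎

**Lemma 2.** Consider limit point potentials. If $\Omega=\mathbb C\setminus[E,\infty)$, assume that they all satisfy $L_q\ge E$.

(a) If $\|Q\|_{L^2(-R-1,R+1)}\le\Lambda$ and $z$ lies in a compact subset of $\Omega$, then $h$ is bounded in $H^1(-R,R)$ uniformly in $q$ and $z$. For fixed nonreal $z$, we also have $|\operatorname{Im}h|\ge c>0$ on $[-R,R]$ uniformly in $q$.

(b) If $Q_n\to Q$ in $L^2_{\rm loc}$, then $h(q_n;z)\to h(q;z)$ in $H^1_{\rm loc}$ for each $z\in\Omega$.

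*Proof.* (a) At one fixed $z_0\in\Sigma$, Lemma 1 bounds $|p_\pm|$ above and $|\operatorname{Im}h|$ below. The Herglotz representation extends the first bound to compact subsets of $\Omega$, and Harnack's inequality extends the second to nonreal $z$. Finally, $h'=-h(2Q+p_++p_-)$.

(b) Solutions of (2.1) depend continuously on $Q$. For nonreal $z$ the sequence $p_{n,+}(0)$ is bounded. By the integral identity in (W1) and Fatou's lemma, any subsequential limit $m$ makes $\Phi\,(1,m)^T$ square integrable on $(0,\infty)$. Hence $p_{n,+}(0)\to p_+(0)$. Vitali's theorem extends this to $z\in\Omega$. The same holds for $p_-$. Thus $p_{n,\pm}\to p_\pm$ locally uniformly in $x$, and the formula for $h'$ finishes the proof. ∎

In particular, the integrand in (G) is measurable and bounded in $H^{-1}_{\rm loc}$.

## 3. Normalizing the Weyl solutions in time

Let $q$ satisfy (G) on $J$. After a translation, $J$ contains an interval $K=[-\ell_0,\ell_0]$ with $0<\ell_0\le1$. Set $q(0)=q_0$, and choose primitives $Q\in L^\infty(I;L^2_{\rm loc})$.

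Select a sequence of distinct spectral parameters for (G) that converges in $\Omega$. There is a set $I_0\subset I$ of full measure, containing $0$, on which $q(t)$ is limit point, $Q(t)$ is bounded in $L^2_{\rm loc}$, and (G) holds along this sequence. By Lemma 2(a), both sides of (G), paired with a test function, are holomorphic in $\Omega$. They also commute with conjugation. Hence (G) holds on $J$ for all $t\in I_0$ and all nonreal $z$.

Fix a real even $\phi\in C_c^\infty(K^\circ)$ with $\int\phi=1$. For $t\in I_0$ define $\Theta(t,x;z)$, for $x\in\mathbb R$, by
$$\Theta'=h,\qquad \int\phi\,\Theta(t)\,dx=\int_0^t\langle vh,\phi\rangle\,ds .$$
Then
$$\Theta(t)-\Theta(0)=\int_0^tvh\,ds\qquad\text{on }J, \tag{3.1}$$
because the two sides have the same derivative and the same pairing with $\phi$.

Using the principal square root, define the Baker–Akhiezer functions
$$\Psi_\pm=(2h)^{-1/2}e^{\mp\Theta}.$$
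By (2.2), $\Psi_\pm'/\Psi_\pm=w_\pm$ and $\Psi_+\Psi_-'-\Psi_+'\Psi_-=1$. So these are Weyl solutions, normalized as in (W2). Let $N(t;z)$ be the matrix whose columns are their Cauchy data $n_+,n_-$. Then $\det N=1$.

**Lemma 3.** Fix $t\in I_0$. As $z\to\infty$ in $\Sigma$, locally uniformly in $x$,
$$h=k+O(|k|^{1/2}),\qquad \Theta=kx-4k^3t+o(|k|).$$

*Proof.* Lemma 1 gives the first claim. It also gives $\Theta(t,x)-\int\phi\,\Theta(t)=kx+O(1)$.

Let $\delta(s,k)=\sum_\pm\|w_\pm(s)\pm k\|_{L^2(-1,1)}$. By (2.2), $\delta$ bounds the $L^2(-1,1)$ norms of $h-k$ and $\mu$. So (2.3) gives
$$|\langle vh,\phi\rangle+4k^3|\le C\big(\delta+|k|\delta^2\big).$$
By Lemma 1, $\delta$ is bounded uniformly in $s\in I_0$ and tends to $0$ for each such $s$. Integrate in $s$ and apply dominated convergence. ∎

The next lemma extends the conservation law to all linear combinations of $\Psi_\pm$. It expresses the classical Möbius invariance of the Schwarzian KdV equation.

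**Lemma 4.** Fix a nonreal $z$. The functions $h,\Theta,\Psi_\pm$ extend continuously from $I_0\times K$ to $I\times K$. Suppose that $\psi=\alpha\Psi_++\beta\Psi_-$, with constant $\alpha,\beta$, has no zero in $[t_0,t_1]\times K'$, where $K'\subset K$ is a compact interval. Then, for test functions $\chi$ supported in the interior of $K'$,
$$\int\chi\,\psi^{-2}\,dx\,\Big|_{t_0}^{t_1}=-\int_{t_0}^{t_1}\langle v\psi^{-2},\chi'\rangle\,dt. \tag{3.2}$$

*Proof.* On $I_0$, the function $h$ is bounded in $H^1(K^\circ)$, and by (G) it is Lipschitz into $H^{-2}(K^\circ)$. The embedding $H^1(K^\circ)\subset C(K)$ is compact, so $h$ is uniformly continuous into $C(K)$. Since $|\operatorname{Im}h|\ge c$, all the extensions exist. The identities (3.1) and $\Theta'=h$ then hold on $K^\circ$ for all $t\in I$.

Choose $\alpha_1,\beta_1$ with $\alpha\beta_1-\alpha_1\beta=1$, and put
$$F(\theta)=\frac{\alpha_1e^{-\theta}+\beta_1e^\theta}{\alpha e^{-\theta}+\beta e^\theta}.$$
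Then $F_\theta=2(\alpha e^{-\theta}+\beta e^\theta)^{-2}$, so $\partial_xF(\Theta)=F_\theta(\Theta)h=\psi^{-2}$.

Let a superscript $\sigma$ denote mollification in $x$ at scale $\sigma$. For small $\sigma$, the function $\Theta^\sigma$ stays away from the poles of $F$ on $[t_0,t_1]\times\operatorname{supp}\chi$. By (3.1),
$$\int\chi'F(\Theta^\sigma)\,dx\,\Big|_{t_0}^{t_1}=\int_{t_0}^{t_1}\big\langle(vh)^\sigma,\chi'F_\theta(\Theta^\sigma)\big\rangle\,dt .$$
For $t\in I_0$, the two entries of the pairing converge in $H^{-1}_{\rm loc}$ and $H^1$ respectively, with bounds uniform in $t$. Letting $\sigma\to0$ and integrating by parts on the left gives (3.2). ∎

## 4. The time transfer matrix is entire

**Proposition 5.** For $t\in I_0$, the matrix $T(t;z)=N(t;z)N(0;z)^{-1}$ extends to an entire function of $z$, and
$$\|T(t;z)\|\le\exp\big(C(1+|z|)^{3/2}\big).$$

*Proof.* We first prove a small-scale statement.

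> There is an absolute $\varepsilon>0$ with the following property. Suppose that the conclusions of Lemma 4 hold with $K=[-1,1]$, and that $\|Q(t)\|_{L^2(-1,1)}\le\varepsilon$ on $I_0$. If $s,t\in I_0$ and $|t-s|\le\varepsilon$, then $N(t;z)N(s;z)^{-1}$ extends holomorphically to $|z|<\varepsilon$, with norm bounded by an absolute constant.

In Steps 1–3, the implied constants are absolute and independent of $\varepsilon$. We write $\mathbf e_1,\mathbf e_2$ for the standard basis of $\mathbb C^2$.

*Step 1: coordinates on the space of solutions.* For $t\in I_0$ and $|z|<\varepsilon$, let $\psi_{t,z,\xi}$ be the solution for the potential $q(t)$ with Cauchy data $\xi$. By (2.1) and Gronwall's inequality,
$$\|\psi_{t,z,\xi}-\xi_1-\xi_2x\|_{H^1(-1,1)}=O(\varepsilon|\xi|). \tag{4.1}$$
Choose $\chi_1,\chi_2\in C_c^\infty(-1,1)$ with $-2\int\chi_i\,x^{j-1}dx=\delta_{ij}$ for $i,j\in\{1,2\}$. Put
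$$\Gamma(\psi)=\Big(\int\chi_i\,(\psi^{-2}-1)\,dx\Big)_{i=1,2}.$$
On a small ball $\mathcal B=\{|\xi-\mathbf e_1|\le r\}$, the map $\xi\mapsto\Gamma(\psi_{t,z,\xi})$ has derivative $\mathrm{Id}+O(r+\varepsilon)$. Its value at $\mathbf e_1$ is $O(\varepsilon)$.

Fix a small absolute $r$, and take $\varepsilon\ll r$. For $|\eta|<r/4$, the map $\xi\mapsto\xi-\Gamma(\psi_{t,z,\xi})+\eta$ is then a $\frac12$-contraction of $\mathcal B$ into itself. So $\Gamma(\psi_{t,z,\xi})=\eta$ has exactly one solution in $\mathcal B$,
$$\xi=\Xi(t,z,\eta)=\mathbf e_1+O(|\eta|+\varepsilon).$$
As a uniform limit of iterates, $\Xi$ is holomorphic in $(z,\eta)$ and measurable in $t$.

*Step 2: an ODE that is holomorphic in $z$.* Define
$$V(t,z,\eta)=\Big(-\big\langle(2q(t)+4z)\,\psi_{t,z,\Xi(t,z,\eta)}^{-2},\,\chi_i'\big\rangle\Big)_{i=1,2}.$$
By (4.1), $V=O(1)$. It is measurable in $t$ and holomorphic in $(z,\eta)$, hence uniformly Lipschitz in $\eta$ on $|\eta|\le r/8$.

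Fix $\xi$ with $|\xi-\mathbf e_1|\le\varepsilon$. Picard iteration solves
$$\dot\eta=V(t,z,\eta),\qquad\eta(s)=\Gamma(\psi_{s,z,\xi}) \tag{4.2}$$
uniquely on $I_s=I\cap[s-\varepsilon,s+\varepsilon]$. The solution $\eta(t,z)$ is $O(\varepsilon)$ and is holomorphic on the whole disc $|z|<\varepsilon$.

*Step 3: identification.* Let $z$ be nonreal, and put $\psi=(\Psi_+,\Psi_-)N(s;z)^{-1}\xi$. Its Cauchy data at time $t\in I_0$ are $\xi(t)=N(t;z)N(s;z)^{-1}\xi$. Let $I'$ be the largest subinterval of $I_s$ containing $s$ on which $\|\psi(t)-1\|_{C[-1,1]}<r/2$. It is relatively open, by the continuity in Lemma 4.

For $t\in I'\cap I_0$, (4.1) gives $|\xi(t)-\mathbf e_1|\le r/2+O(\varepsilon|\xi(t)|)$, so $\xi(t)\in\mathcal B$. By (3.2) and (4.1), $\Gamma(\psi(t))$ is then Lipschitz on $I'$ with constant $O(1)$, and so it is $O(\varepsilon)$. Step 1 now gives $\xi(t)=\Xi(t,z,\Gamma(\psi(t)))$. Thus (3.2) says that $\Gamma(\psi(t))$ solves (4.2), and hence
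$$N(t;z)N(s;z)^{-1}\xi=\Xi\big(t,z,\eta(t,z)\big)=\mathbf e_1+O(\varepsilon)\qquad(t\in I'\cap I_0). \tag{4.3}$$
In particular $\|\psi(t)-1\|_{C[-1,1]}\le r/4$ on a dense subset of $I'$. By continuity, $I'=I_s$.

The middle term of (4.3) is holomorphic on the disc. Taking $\xi=\mathbf e_1$ and $\xi=\mathbf e_1+\varepsilon\mathbf e_2$ proves the small-scale statement.

*Step 4: scaling.* For $0<\ell\le\ell_0$, replace $\psi$, $Q$ and $z$ by $\psi(\ell^3t,\ell x)$, $\ell Q(\ell^3t,\ell x)$ and $\ell^2z$. This preserves (2.1) and (3.2), and multiplies Cauchy data by $\operatorname{diag}(1,\ell)$. The new primitive has $L^2(-1,1)$ norm at most $C\ell^{1/2}$.

Given $\varrho\ge1$, take $\ell=c\varrho^{-1/2}$, with $c$ small and independent of $\varrho$. In the original variables, the small-scale statement then applies for $|z|<\varrho$ and for time steps of length at most $\varepsilon\ell^3$. Join $0$ to $t$ by $O(\ell^{-3})$ such steps with endpoints in $I_0$, and multiply the matrices. This extends $T(t;\cdot)$ to $|z|<\varrho$, with norm at most $\ell^{-1}\exp(C\ell^{-3})$. The extensions for different $\varrho$ agree by the identity theorem. ∎

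**Remark 6.** The proofs of Lemmas 3 and 4 and Proposition 5 do not use that $q$ is real, and they treat one value of $z$ at a time. They therefore apply to complex $q$, with $z$ restricted to the large points of $\Sigma$, under the following hypotheses for those $z$:

* there are solutions $w_\pm$ of $w'+w^2=q-z$, measurable in $t$, that obey the conclusions of Lemma 1;
* the function $h=(w_--w_+)/2$ satisfies (G) for $t\in I_0$.

The bounds on $h$ needed in Lemma 4 then follow directly from the conclusions of Lemma 1. We use this remark only for focusing mKdV.

## 5. Proof of Theorem A

Let $q_1,q_2$ have the same datum. Use the same $\phi$ and the same primitive of $q_0$ for both, so that $N_1(0;z)=N_2(0;z)$. Fix a time $t$ that lies in both sets $I_0$. From now on all objects refer to this time.

By Proposition 5 and $\det T_j=1$, the matrix
$$S=N_2N_1^{-1}=T_2T_1^{-1}$$
is entire, of order at most $3/2$. It is real on $\mathbb R$, since $N_j(\bar z)=\overline{N_j(z)}$. By its definition,
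$$n_{2,\pm}=Sn_{1,\pm},\qquad M_2=SM_1S^T .$$

*Step 1: an isometry.* If $a,b$ are entire $\mathbb C^2$-valued functions and $R>0$, then
$$a(z)^TM_j(z)b(z)-\int_{(-R,R)}\frac{a(\lambda)^Td\rho_j(\lambda)\,b(\lambda)}{\lambda-z}\quad\text{extends holomorphically across }(-R,R). \tag{5.1}$$
This follows from the Herglotz representation, because difference quotients of entire functions are entire.

Apply (5.1) to the entries of $M_2=SM_1S^T$. Stieltjes inversion gives $d\rho_2=S\,d\rho_1S^T$. So multiplication by $S^T$ is an isometry from $L^2(\rho_2)$ to $L^2(\rho_1)$, and
$$\mathcal U=\mathcal F_1^{-1}S^T\mathcal F_2$$
is a bounded operator on $L^2(\mathbb R)$.

*Step 2: a resolvent formula.* Let $f_1,f_2\in L^2$ be real and supported in disjoint compact intervals. We use upper signs if $f_2$ is supported to the right of $f_1$, and lower signs otherwise. We claim that, for nonreal $z$,
$$\int f_1\,(L_{q_1}-z)^{-1}\mathcal Uf_2\,dx=\int f_2\Psi_{2,\pm}\,dx\int f_1\Psi_{1,\mp}\,dx . \tag{5.2}$$

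By (W2), the left side is $\int(\lambda-z)^{-1}d\nu$, where $d\nu=\hat f_2^TS\,d\rho_1\hat f_1$. The measure $\nu$ is finite, by Step 1 and the Cauchy–Schwarz inequality. Since $\det N_1=1$, the right side equals
$$\hat f_2^TS\,n_{1,\pm}n_{1,\mp}^T\hat f_1=\hat f_2^TS\Big(M_1\pm\tfrac12\begin{pmatrix}0&1\\-1&0\end{pmatrix}\Big)\hat f_1 .$$
By (5.1), the difference $H(z)$ of the two sides is entire.

We have $\|M_1(z)\|\le C(1+|z|^2)/|\operatorname{Im}z|$, and therefore
$$|H(z)|\le\frac{\exp\big(C(1+|z|)^{3/2}\big)}{|\operatorname{Im}z|}.$$
Averaging the subharmonic function $|H|^{1/2}$ over unit discs removes the denominator. So $H$ has order at most $3/2$.

Now let $z\to\infty$ in $\Sigma$. The left side of (5.2) tends to zero. Let $d>0$ be the distance between the two intervals. In Lemma 3, the term $-4k^3t$ is the same for both solutions. Hence, for $x\in\operatorname{supp}f_2$ and $y\in\operatorname{supp}f_1$,
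$$|\Psi_{2,\pm}(x)\Psi_{1,\mp}(y)|\le\exp\big(-d\operatorname{Re}k+o(|k|)\big). \tag{5.3}$$
Thus $H\to0$ along $\Sigma$. The four sectors have opening $\pi/2<2\pi/3$, so $H$ is bounded by the Phragmén–Lindelöf principle. Therefore $H=0$, which proves (5.2).

*Step 3: $\mathcal U$ is a multiplication operator.* Multiply (5.2) by $-z$ and let $z\to\infty$ in $\Sigma$. The left side tends to $\int f_1\,\mathcal Uf_2$. By (5.3), the right side tends to $0$.

By density, $\mathcal U$ preserves both $L^2(-\infty,a)$ and $L^2(a,\infty)$, for every $a$. It therefore commutes with multiplication by every bounded function. Hence $\mathcal U$ is multiplication by some $\omega\in L^\infty(\mathbb R)$.

*Step 4: conclusion.* By the formula for $G$ in (W2), the left side of (5.2) is now $\int\omega f_2\Psi_{1,\pm}\int f_1\Psi_{1,\mp}$. Varying $f_1$ and $f_2$ gives
$$\Psi_{2,+}=\omega\Psi_{1,+},\qquad\Psi_{2,-}=\omega\Psi_{1,-}\qquad\text{a.e.}$$
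Dividing, we get $e^{2\Theta_1}=e^{2\Theta_2}$. Hence $h_1=h_2$, and (2.2) gives $q_1(t)=q_2(t)$. ∎

## 6. Green solutions of defocusing mKdV

Let $u\in L^2_{\rm loc}$ be real and let $\kappa>0$. Consider the Lax system
$$y_1'=\kappa y_1+uy_2,\qquad y_2'=uy_1-\kappa y_2 .$$
This is a self-adjoint Dirac system at a nonreal spectral parameter, and such systems are always limit point at $\pm\infty$ [We]. So there are solutions $y^\pm$, square integrable near $\pm\infty$, with $y_1^-y_2^+-y_2^-y_1^+=1$. The diagonal Green functions denoted by $1+\gamma$, $g_+$ and $g_-$ in [FKV, O] are, respectively,
$$A=y_1^-y_2^++y_2^-y_1^+,\qquad B=y_2^-y_2^++y_1^-y_1^+,\qquad m=y_2^-y_2^+-y_1^-y_1^+ .$$

Following [FKV, Definition 3.11], but without its growth restriction, we call $u\in C(I;L^2_{\rm loc})$ a *Green solution* if, for all $\kappa\ge1$, the time-integrated forms of
$$m_t=-m'''+6u^2m',\qquad A_t=-A'''+\big(6u^2A-12\kappa um-12\kappa^2A\big)' \tag{6.1}$$
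hold in $\mathcal D'(\mathbb R)$.

The next lemma is a local version of Ouyang's transfer result. The device of dividing by $1-m^2$ is taken from [O].

**Lemma 7.** If $u$ is such a solution, then $q_\pm=u^2\pm u'$ are Green solutions of KdV.

*Proof.* Direct computation gives
$$A'=2uB,\qquad B'=2uA-2\kappa m,\qquad m'=-2\kappa B,\qquad A^2-B^2=1-m^2=:D. \tag{6.2}$$
If $y$ solves the Lax system, then $y_1\pm y_2$ solves the Schrödinger equation for $q_\pm$ at $z=-\kappa^2$. Computing the Wronskian shows that the diagonal Green function of $q_\pm$ is $(A\pm B)/(2\kappa)$. In particular, $D$ has no zeros. Lemma 2(b) gives $A,B\in C(I;H^1_{\rm loc})$, and then (6.2) gives $m\in C(I;H^2_{\rm loc})$.

Put $\vartheta=2u^2-4\kappa^2$. By (6.2), the equations (6.1) become
$$m_t=2\kappa(2u'A-\vartheta B),\qquad A_t=(\vartheta A-2u'B)'-8\kappa u'm .$$
Differentiating the first in $x$ gives $B_t=-(2u'A-\vartheta B)'$. With $P=A-B$ and $v=\vartheta+2u'=2q_++4z$, we obtain
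$$P_t-(vP)'=-8\kappa u'm,\qquad m_t-vm'=4\kappa u'(A+B).$$

Locally in $x$, we have $P\in C_tH^1\cap C^1_tH^{-2}$ and $m\in C_tH^2\cap C_t^1H^{-1}$. The products $H^2\times H^{-2}\to H^{-2}$ and $H^1\times H^{-1}\to H^{-1}$ are continuous. So difference quotients justify the chain and product rules for $P/D$, and
$$\Big(\frac PD\Big)_t-\Big(\frac{vP}D\Big)'=-\frac{8\kappa u'm}D+\frac{2mP}{D^2}\,4\kappa u'(A+B)=0 .$$
Since $h(q_+;-\kappa^2)=\kappa P/D$, this is (G) for $q_+$, with $\Omega=\mathbb C\setminus[0,\infty)$. The substitution $(u,A,B,m)\mapsto(-u,A,-B,-m)$ gives the result for $q_-$. ∎

**Lemma 8.** Let $u_1,u_2\in L^\infty(I;L^2_{\rm loc})$ be real and continuous into $\mathcal D'$, with common initial value $u_0$. Suppose that $u_j^2\pm u_j'$ are Green solutions with data $u_0^2\pm u_0'$. Then $u_1=u_2$.

*Proof.* By Theorem A, $u_1'=u_2'$ and $u_1^2=u_2^2$ for a.e. $t$. Thus $u_1-u_2=d(t)$ is independent of $x$ and continuous, with $d(0)=0$.

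Suppose that $\{d\ne0\}$ has a component. For a.e. $t$ in it, $u_1=-u_2=d/2$. So $u_1^2+u_1'=d^2/4$ and $h=(d^2/4-z)^{1/2}$ are independent of $x$. By (G), $d^2$ is then constant on the component. This is impossible, since $d$ vanishes at the endpoint nearer to $0$. ∎

Lemmas 7 and 8 prove Theorem B.

## 7. Proof of Theorem D

As in [CKV], we mollify the solution and control the resulting forcing term. By weak continuity, the $L^2_{\rm uloc}$ bound holds at every time.

For KdV, let $q_n$ be the mollification of $q$ in $x$ at scale $1/n$, with a compactly supported mollifier. Put $R_n=3\big((q^2)_n-q_n^2\big)$.

For mKdV, put $U=u$ in the defocusing case and $U=iu$ in the focusing case. In both cases $U_t=-U'''+2(U^3)'$. Let $U_n$ be the mollification of $U$, and put
$$q=U^2+U',\qquad q_n=U_n^2+U_n',\qquad R_n=2\big((U^3)_n-U_n^3\big).$$

The error $\mathcal E_n=\partial_tq_n+q_n'''-6q_nq_n'$ is
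$$\mathcal E_n=R_n'\quad\text{(KdV)},\qquad\mathcal E_n=(\partial_x+2U_n)R_n'\quad\text{(mKdV)}.$$
The hypotheses give $R_n\to0$ in $X=L^1(I\times\mathbb R,e^{-|x|}\,dx\,dt)$.

### 7.1 Uniform estimates

Let $\Sigma_*$ be the set of sufficiently large $z\in\Sigma$. The threshold depends only on the $L^\infty_tL^2_{\rm uloc}$ bounds.

For KdV, apply Lemma 1 around each integer $j$, with the primitive $\int_j^xq$. These primitives are uniformly bounded on $(j-2,j+2)$. So for fixed $z\in\Sigma_*$, the functions $w_\pm$ attached to $q(t)$ and $q_n(t)$ are uniformly bounded.

For mKdV the potential may be complex, so we construct $w_\pm=U+b_\pm$ directly. The Riccati equation becomes
$$b'=-z-b^2-2Ub. \tag{7.1}$$
Write $b_-=k+a$ and solve $a=-e_k*\big(a^2+2U(k+a)\big)$. We have $\|e_k\|_1\le3/(2|k|)$ and $\||e_k|*|U|\|_\infty\le C|k|^{-1/2}$. So this is a contraction on the ball $\|a\|_\infty\le|k|/6$. The function $b_+$ is obtained by reflection. We get
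$$\|b_\pm\pm k\|_\infty\le C|k|^{1/2}, \tag{7.2}$$
and $b_\pm$ is the only solution of (7.1) on $\mathbb R$ that stays within $|k|/6$ of $\mp k$. By this uniqueness and the Arzelà–Ascoli theorem, $U\mapsto b_\pm$ is continuous from $L^2_{\rm loc}$ to $H^1_{\rm loc}$ on the given ball of $L^2_{\rm uloc}$.

The conclusions of Lemma 1 hold for these $w_\pm$. Indeed, reality of $q$ was used there only for (2.4) and its reflection. With $Q=U+\int_j^xU^2$ we have $p_\pm=b_\pm-\int_j^xU^2$, so these inequalities follow from (7.2).

In all cases $\|w_\pm\pm k\|_{L^2(j-1,j+1)}\le C$, uniformly in $j$, $t$, $n$ and $k$. After increasing the threshold defining $\Sigma_*$, the solutions $\psi_\pm=\exp\int w_\pm$ satisfy
$$|\psi_\pm(y)/\psi_\pm(x)|\le Ce^{-|x-y|}\qquad\text{for }\pm(y-x)\ge0 . \tag{7.3}$$
For real potentials they are therefore the Weyl solutions. By (7.3), the operator
$$\mathcal K_\pm f(x)=-\int_x^{\pm\infty}\frac{\psi_\pm(y)^2}{\psi_\pm(x)^2}f(y)\,dy$$
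inverts $\partial_x+2w_\pm$ on bounded functions, and it is bounded on $X$ uniformly in $n$.

### 7.2 Distributional solutions satisfy (G)

Fix $z\in\Sigma_*$. We compute with the smooth potential $q_n$, dropping the subscripts $n$ and $\pm$.

The difference $w(t)-w(s)$ is the bounded solution of
$$\big(\partial_x+w(t)+w(s)\big)\big(w(t)-w(s)\big)=q(t)-q(s).$$
It is given by the formula for $\mathcal K$, with $\psi(t)\psi(s)$ in place of $\psi^2$. For fixed $n$ we have $\partial_tq\in L^1_tL^\infty_x$. Hence $w$ is absolutely continuous in $t$, with $\partial_tw=\mathcal K\partial_tq$.

The Riccati equation gives
$$(\partial_x+2w)(vw-q')'=-q'''+6qq'.$$
Therefore
$$\partial_tw=(vw-q')'+\mathcal K\mathcal E. \tag{7.4}$$

For KdV, $\mathcal K\mathcal E=R-2\mathcal K(wR)$, which tends to $0$ in $X$.

For mKdV, (7.1) gives $b'+2wb=b^2-z$, and so
$$(\partial_x+2w)(R'-2bR)=\mathcal E-2(b^2-z)R .$$
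No factor of $U$ multiplies $R$ in the last term, which is why $L^3$ integrability suffices. Writing $o(1)$ for terms that tend to zero in $X$, we get
$$\mathcal K\mathcal E=R'-2bR+2\mathcal K\big((b^2-z)R\big)=R'+o(1). \tag{7.5}$$
The term $R'$ cancels in $2h=w_--w_+$.

In every case, then, $\partial_th_n=(v_nh_n)'+o(1)$. For each $t$ we have $q_n\to q$ in $H^{-1}_{\rm loc}$ and $h_n\to h$ in $H^1_{\rm loc}$, with uniform bounds. By dominated convergence, (G) holds for all $t\in I$ and all $z\in\Sigma_*$.

Theorem A now proves part 1 of Theorem D. For defocusing mKdV, apply the above to $u$ and to $-u$, and use Lemma 8.

### 7.3 Focusing mKdV

Now $\overline U=-U$. Take $Q=U+\int_0^xU^2$, so that $n_\pm=\Psi_\pm(0)\,(1,b_\pm(0))^T$. By Remark 6, Lemmas 3 and 4 and Proposition 5 apply. A symmetry of $T$ will replace the spectral theorem.

*Step 1: a further evolution law.* Put
$$\tilde v=v-4U',\qquad\tilde w_\pm=w_\pm+\frac{b_\pm'}{b_\pm}=-U-\frac z{b_\pm},\qquad\tilde h=\frac{\tilde w_--\tilde w_+}2=\frac{zh}{b_+b_-}.$$
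For the mollified solution, subtract the equation for $U_n$ from (7.4) and use (7.5). This gives
$$\partial_tb=(vb+4zU)'+o(1). \tag{7.6}$$
Moreover,
$$\frac{(vb+4zU)'}b=v'+v(\tilde w-w)-4U'(\tilde w+U)=\tilde v\tilde w-vw+2U''.$$
Divide (7.6) by $b$, subtract the equations for the two signs, and let $n\to\infty$. We obtain, in time-integrated form,
$$\partial_t\log(-b_-/b_+)=2\tilde v\tilde h-2vh. \tag{7.7}$$
The logarithm is well defined by (7.2). The limit of (7.6) also shows that $b_\pm$ is continuous in $(t,x)$, by the argument used for $h$ in Lemma 4.

*Step 2: the symmetry.* For a function of $z$, write $f^*(z)=\overline{f(\bar z)}$. Both $b_\pm^*$ and $-z/b_\pm$ solve (7.1) with $-U$ in place of $U$, and both are $\mp k+O(|k|^{1/2})$. So they are equal. It follows that
$$w_\pm^*=\tilde w_\pm,\qquad h^*=\tilde h,\qquad v^*=\tilde v .$$
Comparing logarithmic derivatives gives $b_\pm\Psi_\pm=c_\pm\Psi_\pm^*$, with $c_\pm$ independent of $x$. These factors satisfy
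$$c_+c_-=z,\qquad \frac{c_-}{c_+}=\frac{b_-}{b_+}\,e^{2\Theta-2\Theta^*}.$$
The last expression is independent of $t$, by (3.1) and (7.7). By continuity, $c_\pm$ are independent of $t$.

Let $\mathsf C=\begin{pmatrix}0&1\\-z&0\end{pmatrix}$. Then $c_\pm n_\pm^*=\mathsf Cn_\pm$, and hence
$$T^*\mathsf C=\mathsf CT .$$
This holds on $\Sigma_*$, and so for all $z$.

*Step 3: comparison.* Take two solutions with the same datum, fix $t$, and put $S=T_2T_1^{-1}=N_2N_1^{-1}$. Then $S$ is entire of order at most $3/2$, with $\det S=1$ and $S^*\mathsf C=\mathsf CS$. For real $z$ this gives
$$S_{22}=\overline{S_{11}},\qquad S_{21}=-z\overline{S_{12}},\qquad|S_{11}|^2+z|S_{12}|^2=1. \tag{7.8}$$

By Lemma 3 and (7.2), on $\Sigma_*$ we have
$$\|S\|\le C|k|\,e^{|\Theta_1(t,0)-\Theta_2(t,0)|}=e^{o(|z|^{1/2})}.$$
In each sector between rays of $\Sigma$, with bisector $\arg z=\theta$, apply the Phragmén–Lindelöf principle to $S(z)\exp\big(-\varepsilon(e^{-i\theta}z)^{1/2}\big)$. This gives $\|S(z)\|\le C_\varepsilon e^{\varepsilon|z|^{1/2}}$ on $\mathbb C$, for every $\varepsilon>0$.

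So $S_{11}(\zeta^2)$ and $\zeta S_{12}(\zeta^2)$ are entire functions of exponential type zero. By (7.8) they are bounded for real $\zeta$, and hence they are constant. The second vanishes at $\zeta=0$. Thus $S$ is a constant diagonal matrix.

It follows that $b_{2,+}(t,0;z)/b_{1,+}(t,0;z)=S_{22}/S_{11}$ is independent of $z$. By (7.2), this ratio equals $1$. The choice of spatial origin was arbitrary, so $b_{1,+}(t,x)=b_{2,+}(t,x)$ for all $x$. Equation (7.1) now gives $U_1(t)=U_2(t)$. ∎

## 8. Proof of Corollary C

1. Schwartz solutions and smooth periodic solutions are Green solutions, by Section 7.2. By the continuation argument in Section 3, they satisfy (G) for all nonreal $z$. The solutions of [KV] and [KT] are limits of such solutions in $C(I;H^{-1}(\mathbb R))$ and $C(I;H^{-1}(\mathbb T))$. By Lemma 2, (G) passes to the limit. Apply Theorem A.

2. We use three facts from [KMV, Section 7]. The paths are almost surely continuous in a weighted $H^{-1}$ space. Each $q(t)$ is distributed as white noise. For each $z$ in a set of nonreal parameters with nonempty interior, (G) holds almost surely.

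   White noise is almost surely limit point [Mi]. By Fubini's theorem, almost surely $q(0)$ and a.e. $q(t)$ are limit point. The Green functions of [KMV] are limits of those of truncated potentials, so they agree with ours by Lemma 2(b). Choosing a convergent sequence of parameters, we see that almost every path is a Green solution. Apply Theorem A.

3. The Gibbs solutions of [FKV] almost surely satisfy (6.1) and $\langle x\rangle^{-1}u\in C_tL^2(\mathbb R)$. Apply Theorem B. ∎
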